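\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage{hyperref}

\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fg}{\mathfrak g}
\newcommand{\cS}{\mathcal S}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\id}{\mathrm{id}}

\begin{document}

\title[Smoothness of compact center foliations]{On the smoothness of compact center foliations of conservative higher rank abelian actions}
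\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study volume preserving $C^\infty$ actions of $\ZZ^k$ that contain one partially hyperbolic element with compact center leaves and induce, on the space of these leaves, an affine action on a nilmanifold without rank-one factors. We show that the center foliation is always $C^1$, that it is $C^r$ when the element is $r$-normally hyperbolic, and that this threshold is optimal. The center may have any dimension, and no bunching, quasiconformality or Weyl chamber condition is needed. This removes the pathological alternative from the higher rank dichotomies of Damjanovi\'c and Xu and answers their question about it. If the center is one-dimensional, the action is essentially affine.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the regularity of the center foliation of a volume preserving partially hyperbolic $\ZZ^k$-action with compact center leaves. For a single diffeomorphism this foliation can be very irregular. Shub and Wilkinson \cite{SW} found conservative diffeomorphisms of $\TT^3$ for which a set of full volume meets every center circle in a null set. Foliations that fail to be absolutely continuous in this way are called \emph{pathological}. Avila, Viana and Wilkinson \cite{AVW} showed that in several settings the only alternative to pathology is rigidity.

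In higher rank one expects rigidity alone. For Anosov actions on nilmanifolds without rank-one factors, the conjugacy to the affine model is smooth, by Fisher--Kalinin--Spatzier \cite{FKS} and Rodriguez Hertz--Wang \cite{RW}. For actions with compact center leaves, Damjanovi\'c and Xu \cite{DX} obtained a dichotomy: a conservative circle extension over a maximal Cartan action is essentially a product, or else its center foliation is pathological. They proved a similar dichotomy for centers of any dimension, assuming bunching, quasiconformality and the existence of a partially hyperbolic element in every Weyl chamber. They asked whether the pathological case can occur in higher rank. We show that it cannot, and that a single partially hyperbolic element suffices (see Section \ref{s:setting} for the definitions).

\begin{maintheorem}\label{t:intro}
Let a $C^\infty$ conservative $\ZZ^k$-action be fibered over an affine Anosov action without rank-one factors. Then its center foliation is $C^1$, and so is not pathological. If the center is one-dimensional, then up to a finite cover and a finite index subgroup the action is smoothly conjugate to an affine action on a nilmanifold.
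\end{maintheorem}

The closest earlier results concern one-dimensional centers. Damjanovi\'c, Wilkinson and Xu \cite{DWX} excluded pathology for ergodic circle extensions on tori over maximal actions, and Sandfeldt \cite{Sa} proved global rigidity for a class of actions on Heisenberg nilmanifolds. In Theorem \ref{t:intro} the center leaves are arbitrary closed manifolds, and their dynamics is restricted only by the partial hyperbolicity of one element. In particular the center exponents need not be zero or small. In this generality the center foliation need not be $C^\infty$, and we determine the optimal regularity (Theorems \ref{t:main} and \ref{t:sharp}).

The proofs in \cite{FKS,RW} rest on exponential mixing, which is not available in the presence of a center. We use normal forms near a Lyapunov hyperplane, an idea of Katok--Spatzier \cite{KSp} and Kalinin--Katok \cite{KK}, together with the measure rigidity theorem of Wang \cite{Wa}. The new ingredient is a measurable factor, the \emph{shape}, which records how the projection to the base differs from a polynomial map along a coarse Lyapunov leaf. It is reminiscent of the templates of Tsujii and Zhang \cite{TZ}. We show that the shape is independent of the base, so that many translates of one shape occur again along the center. Since the shape varies differentiably along the center, this forces the projection to be differentiable.

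\section{Setting and statements}\label{s:setting}

\subsection{Fibered actions and rank-one factors}
Let $M$ be a closed connected manifold. An action $\al\colon\ZZ^k\to\mathrm{Diff}^\infty(M)$ is \emph{conservative} if it preserves a smooth positive density. We do not assume ergodicity. We write $C^{r+}$ for ``$C^{r+\eps}$ for some $\eps>0$''.

Let $f$ be a diffeomorphism with an invariant splitting $TM=E^s\oplus E^c\oplus E^u$, where $E^s$ is uniformly contracted and $E^u$ is uniformly expanded. For $r\ge1$, $f$ is \emph{$r$-normally hyperbolic} if for some $n\geq 1$, at every point,
\[
\|Df^n|_{E^s}\|\,\|(Df^n|_{E^c})^{-1}\|^r<1,\qquad \|Df^n|_{E^c}\|^r\,\|(Df^n|_{E^u})^{-1}\|<1 .
\]
The case $r=1$ is \emph{partial hyperbolicity}. We denote the strong stable and unstable foliations by $W^s$ and $W^u$.

\begin{definition}
Let $\rho$ be an affine $\ZZ^k$-action on a compact nilmanifold $X=N/\Gamma$. The action $\al$ is \emph{fibered over $\rho$} if there are $a_0\in\ZZ^k$ and a continuous surjection $\pi\colon M\to X$ such that:
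\begin{enumerate}[(i)]
\item $\pi\circ\al(c)=\rho(c)\circ\pi$ for all $c\in\ZZ^k$;
\item $f=\al(a_0)$ is partially hyperbolic and $\rho(a_0)$ is hyperbolic;
\item the fibers of $\pi$ are the leaves of a foliation $W^c$ tangent to $E^c$ with trivial holonomy.
\end{enumerate}
A \emph{rank-one factor} of $\rho$ is an algebraic quotient torus of $X$, of positive dimension, on which a finite index subgroup of $\ZZ^k$ acts through a virtually cyclic group.
\end{definition}

Suppose that $\al$ preserves a compact center foliation with trivial holonomy. Then $\rho$ and $\pi$ exist as soon as the leaf space is homeomorphic to a nilmanifold \cite{Do,Wal}.

\subsection{Reduction to fiber bundle extensions}

\begin{maintheorem}\label{t:main}
Let $\al$ be conservative and fibered over an action $\rho$ without rank-one factors.
\begin{enumerate}
\item The map $\pi$ sends each leaf of $W^s$ and of $W^u$ onto the corresponding leaf of $\rho(a_0)$ by a $C^\infty$ diffeomorphism. These diffeomorphisms and their inverses have uniformly bounded derivatives of each order.
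\item The map $\pi$ is a $C^{1+}$ submersion. If $f$ is $r$-normally hyperbolic, then $\pi$ and $W^c$ are $C^{r+}$.
\end{enumerate}
\end{maintheorem}

Rank-one factors must be excluded, as the product of the example of \cite{SW} with any affine Anosov action shows.

\subsection{Rigidity results}

\begin{maintheorem}\label{t:circle}
In Theorem \ref{t:main}, suppose that $\dim E^c=1$. Then $\pi$ is $C^\infty$, and up to a finite cover and a finite index subgroup, $\al$ is $C^\infty$ conjugate to an affine action on a nilmanifold. If no two Lyapunov exponents of $\rho$ add up to zero, this action can be taken to be the product of an Anosov action by automorphisms and an action by circle rotations.
\end{maintheorem}

Theorems \ref{t:main} and \ref{t:circle} contain Theorem \ref{t:intro}. In the situation that \cite{DX} left open, no assumption on the leaf space is needed. Recall that a foliation is \emph{uniformly compact} if its leaves are compact with finite holonomy.

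\begin{coro}\label{c:DX}
Let $\al$ be conservative and ergodic. Suppose that it preserves a uniformly compact center foliation $W^c$ of a partially hyperbolic element with $\dim E^u=1$, and that the Lyapunov exponents of volume on $E^s\oplus E^u$ are not all proportional. Then $W^c$ is $C^{1+}$. In particular:
\begin{enumerate}[(a)]
\item the pathological case of \cite[Theorem 2]{DX} occurs only for rank-one actions, and the non-pathology hypothesis in \cite[Theorems 3 and 4]{DX} can be deleted;
\item every $C^\infty$ conservative circle extension over a maximal Cartan action, in the sense of \cite{DX}, is essentially the product of a linear Anosov action on a torus and an action by rotations.
\end{enumerate}
\end{coro}

\subsection{Optimality}

\begin{maintheorem}\label{t:sharp}
For each integer $r\ge2$ there is a conservative ergodic $\ZZ^2$-action, fibered over an action on $\TT^3$ without rank-one factors, such that $f$ is $r'$-normally hyperbolic for all $r'<r$ and no center leaf is $C^r$. There is also a non-conservative action with these last properties whose center leaves are circles.
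\end{maintheorem}

So the threshold in Theorem \ref{t:main}(2) is sharp, and Theorem \ref{t:circle} is false without an invariant volume. We do not know whether Theorem \ref{t:main} holds without one.

\subsection{Organization of the paper}
Section \ref{s:prelim} collects the tools. Sections \ref{s:coord}--\ref{s:ae} show that the lifts of translations along coarse Lyapunov subgroups have smooth orbits almost everywhere. Section \ref{s:unif} makes this uniform and completes the proof of Theorem \ref{t:main}. The last two sections contain the remaining proofs.

\section{Preliminaries}\label{s:prelim}

\subsection{The base action and lifted translations}
The fixed points of $\rho(a_0)$ form a nonempty finite set, which $\rho$ permutes. After passing to a finite index subgroup and a multiple of $a_0$, we may assume that $\rho$ acts by automorphisms. We write $\rho(c)$ also for the induced automorphisms of $N$ and of its Lie algebra $\fn$. We use a right-invariant metric on $N$, and $m$ denotes Haar measure on $X$.

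Let $\fn=\bigoplus\fn_\la$ be the Lyapunov decomposition of $\rho$, where the $\la$ are linear functionals on $\RR^k$. For $c\in\RR^k$, let $N_c^+$ be the connected subgroup with Lie algebra $\fn_c^+=\bigoplus_{\la(c)>0}\fn_\la$. Put $N^u=N_{a_0}^+$ and $N^s=N^+_{-a_0}$. For a functional $\chi\ne0$, let $N^\chi$ be the connected subgroup with Lie algebra $\fn^\chi=\bigoplus_{t>0}\fn_{t\chi}$.

Since $W^c$ is compact with trivial holonomy, two points of one leaf that are close in $M$ are close in the leaf. This gives the following property.
\begin{enumerate}
\item[(Ch)] If $q_n\neq q_n'$ satisfy $\pi(q_n)=\pi(q_n')$ and both converge to $p$, then in a chart the directions of $q_n-q_n'$ accumulate only in $E^c(p)$.
\end{enumerate}

\begin{lemma}\label{l:tau}
We have $\dim N^u=\dim E^u$. For $u\in N^u$ and $p\in M$ there is a unique point $\tau_up\in W^u(p)$ with $\pi(\tau_up)=u\pi(p)$. This defines a continuous action of $N^u$ on $M$, with $\al(c)\tau_u=\tau_{\rho(c)u}\al(c)$, and $u\mapsto\tau_up$ is a homeomorphism onto $W^u(p)$.
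\end{lemma}

\begin{proof}
The map $\pi$ sends local unstable leaves into local unstable leaves. By (Ch) it is injective on local leaves of a uniform size, and hence, by iterating $f^{-1}$, on whole leaves. So $\dim E^u\le\dim N^u$, and likewise $\dim E^s\le\dim N^s$. Both sides add up to $\dim X$, so equality holds. By invariance of domain and compactness, the image of a local leaf contains a ball of uniform radius, on which the inverse depends continuously on $(u,p)$. Iterating $f$ gives surjectivity and continuity everywhere. Equivariance holds because $\al$ preserves $W^u$.
\end{proof}

\begin{lemma}\label{l:erg}
Suppose that $\rho$ has no rank-one factor. Let $b\in\RR^k$ be such that the exponents of $\rho$ vanishing at $b$ are all proportional. Then $N_b^+$ acts ergodically on $(X,m)$.
\end{lemma}

\begin{proof}
Otherwise, by Green's criterion, the image of $N_b^+$ in the maximal quotient torus is not dense. Its closure is invariant, so there is a rationally irreducible quotient torus all of whose exponents satisfy $\la(b)\le0$. These exponents add up to zero, so they vanish at $b$ and are proportional. Thus $\ZZ^k$ acts on this torus through a group of units in a number field whose logarithmic image lies in a line. By Dirichlet's theorem this group is virtually cyclic, a contradiction.
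\end{proof}

\subsection{Invariant manifolds and normal forms}
Let $\mu$ be an $\al$-ergodic component of volume, and let $\mathcal L$ be its set of Lyapunov functionals. By Pesin's formula and Ruelle's inequality, for almost every such $\mu$ all the maps $\al(c)$ satisfy the entropy formula. We fix such a $\mu$. By domination each Oseledets space lies in one of $E^s,E^c,E^u$. Let $I^u\subset\mathcal L$ be the set of exponents of $E^u$.

Call $I\subset\mathcal L$ \emph{admissible} if it is a finite intersection of sets $\{\la:\la(c)>\kappa\}$ with $c\in\ZZ^k$ and $\kappa\ge0$. We use the following known facts.

\begin{enumerate}
\item[(V1)] \cite[Proposition 4.5 and Lemma 4.7]{BRW} For admissible $I$ and almost every $p$, the corresponding fast unstable manifolds intersect in a connected immersed manifold $V_I(p)$ tangent to the sum of the Oseledets spaces of $I$. It depends only on $I$, and $I\subset I'$ implies $V_I(p)\subset V_{I'}(p)$. These manifolds are obtained by iterating the stable manifold theorem, so they are $C^\infty$. We have $V_{I^u}(p)=W^u(p)$. The same statements apply to the $\RR^k$-suspension.

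\item[(V2)] \cite[Theorem A and Corollary 6.1.4]{LY} The conditional measures of $\mu$ on the unstable manifolds of $\al(c)$ are equivalent to leaf volume.

\item[(V3)] \cite{LY} Let $T$ be a $C^2$ diffeomorphism of a closed manifold with an invariant probability measure. Its Pinsker algebra coincides modulo null sets with the algebra of sets saturated by unstable manifolds. There is a measurable partition $\xi$, subordinate to the unstable manifolds, with $T^{-1}\xi\ge\xi$ and $H(T^{-1}\xi\mid\xi)=h(T)$.

\item[(V4)] \cite[Theorem 2.5]{KS} Let $g=\al(c)$, with unstable manifolds $V(p)$. There is a measurable tempered family of $C^\infty$ diffeomorphisms $H_p\colon V(p)\to T_pV(p)$, with $H_p(p)=0$ and $D_pH_p=\id$, such that the maps $H_{gp}\circ g\circ H_p^{-1}$ and $H_q\circ H_p^{-1}$, for $q\in V(p)$, are \emph{sub-resonance} polynomials.
\end{enumerate}

To explain (V4), give each coordinate in an Oseledets space the weight $\la(c)$, and let weights add under products. A polynomial map is sub-resonance if each component involves only monomials of weight at most its own. Constants are allowed. The invertible maps of this kind form a Lie group. In \cite{KS} the measure is ergodic for $g$. The construction there is carried out orbit by orbit and only needs the exponents to be constant, as they are here.

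\subsection{Entropy}
From now until the end of Section \ref{s:unif}, $\rho$ has no rank-one factor.

\begin{lemma}\label{l:haar}
We have $\pi_*\mu=m$.
\end{lemma}

\begin{proof}
Wang's theorem \cite{Wa} states that an ergodic invariant measure of a $\ZZ^k$-action by automorphisms of a nilmanifold is Haar measure, unless, for a finite index subgroup, some nontrivial algebraic factor is virtually cyclic or has zero entropy for every element. The first exception is excluded by hypothesis. In the second, the factor map $M\to X'$ is measurable with respect to the Pinsker algebra of a power of $f$. By (V3), (V2) and continuity, it is constant on almost every Pesin unstable manifold of $f$, and so on some leaf $W^u(p)$. But by Lemma \ref{l:tau} this leaf maps onto an unstable leaf of a hyperbolic automorphism of $X'$, which is not a point.
\end{proof}

In the next lemma $g=\al(c)$, the partition $\xi$ is given by (V3), and we write $\cP^n=\bigvee_{j=0}^{n-1}g^{-j}\cP$.

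\begin{lemma}\label{l:info}
For every $g$-invariant $\sigma$-algebra $\cS$ and every finite partition $\cP$,
\[
H(\cP^n\mid\cS)-H(\cP^n\mid\xi\vee\cS)=o(n).
\]
\end{lemma}

\begin{proof}
Let $h=h_\mu(g)$. Since $H(g^{-1}\xi\mid\xi)<\infty$, there is a countable partition $\cQ$ of finite entropy with $g^{-1}\xi=\xi\vee\cQ$ \cite[\S10]{Ro}. Then $g^{-n}\xi=\xi\vee\cQ^n$. Hence $H(\cQ^n\mid\xi)=nh$ and $H(\cQ^n\mid\xi\vee\cS)=n\kappa$, where $\kappa=H(\cQ\mid\xi\vee\cS)$. For a finite partition $\cR\subset\cS$,
\[
nh\le H(\cR^n)+H(\cQ^n\mid\xi\vee\cR^n)
=H(\cR^n)+\sum_{j=0}^{n-1}H(\cQ\mid\xi\vee g^j\cR^n).
\]
Divide by $n$, let $n\to\infty$, and then let $\cR$ increase to $\cS$. Martingale convergence gives $h\le h(\cS)+\kappa$, where $h(\cS)$ is the entropy of the factor. By the Abramov--Rokhlin formula, $h(g\mid\cS)\le\kappa$.

For $\cP_1=\cP\vee\cQ$ we therefore have $H(\cP_1^n\mid\cS)\le n\kappa+o(n)$, while $H(\cP_1^n\mid\xi\vee\cS)\ge n\kappa$. This proves the claim for $\cP_1$. The difference in the statement is a conditional mutual information, so it is monotone in $\cP$.
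\end{proof}

\section{Proof of Theorem \ref{t:main}: coordinates near a Lyapunov hyperplane}\label{s:coord}

\subsection{Choice of an element}
Fix $\chi\in I^u$. Choose $0\neq b\in\ker\chi$ such that $\la(b)\ne0$ for every exponent $\la$, of $\mu$ or of $\rho$, that is not a real multiple of $\chi$. Define three subsets of $\mathcal L$:
\begin{itemize}
\item $I_1$ consists of the positive multiples of $\chi$ that are not in $I^u$;
\item $I_2$ consists of the positive multiples of $\chi$ in $I^u$;
\item $I_3=\{\la:\la(b)>0\}$.
\end{itemize}
Let $E_j$ be the corresponding bundles and $n_j=\dim E_j$. Since $\chi(a_0)>0$, we have $E_1\subset E^c$ and $E_2\subset E^u$. By domination, the elements of $I_1$ are smaller multiples of $\chi$ than those of $I_2$.

Choose $a,a'\in\ZZ^k$ with $\chi(a)>0$ and $\chi(a')>0$, in directions close to $b$ and $-b$ respectively. We can arrange that every exponent which is not a multiple of $\chi$ has the same sign at $a$, $-a'$ and $b$, and that
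\begin{equation}\label{e:order}
0<\la_1(a)<\la_2(a)<\la_3(a)\qquad\text{for all }\la_j\in I_j .
\end{equation}
Then $\rho(a)$ is hyperbolic, and
\[
I_1\cup I_2=\{\la(a)>0,\ \la(a')>0\},\qquad I_3=\{\la(a)>0,\ \la(-a')>0\}.
\]
The sets $I_2$ and $I_2\cup I_3$ are admissible too. Similarly
\[
N_a^+=N_b^+\rtimes N^\chi,\qquad N_a^+\cap N^+_{a'}=N^\chi,\qquad N_a^+\cap N^+_{-a'}=N_b^+ .
\]

Put $g=\al(a)$. Its unstable manifold $V(p)$ is tangent to $E_1\oplus E_2\oplus E_3$. Using measurable orthonormal frames in the Oseledets spaces, we write the charts of (V4) as
\[
H_p=(z,y,w)\colon V(p)\to\RR^{n_1}\times\RR^{n_2}\times\RR^{n_3}.
\]
By \eqref{e:order}, the transition maps have the form
\[
Q(z,y,w)=\big(Q_1(z),\,Q_2(z,y),\,Q_3(z,y,w)\big).
\]
Each $Q_2(z,\cdot)$ belongs to the Lie group $G$ of invertible sub-resonance polynomial maps of $\RR^{n_2}$. Its Lie algebra $\fg$ consists of polynomial vector fields. Under $g^{-n}$ the nonzero components of lowest weight of a point evolve linearly. Hence the charts send fast manifolds to coordinate subspaces:
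\begin{equation}\label{e:fast}
V_{I_2\cup I_3}(p)=\{z=0\},\qquad V_{I_3}(p)=\{z=0,\ y=0\}.
\end{equation}

We call the points of a $g$-invariant set $\Omega$ of full measure \emph{typical}, choosing $\Omega$ so that the almost everywhere statements at hand hold on it. By (V2) we may assume that $\Omega$ has full leaf volume in $V(p)$ for each typical $p$. All sets considered below arise from Borel sets by projections and countable operations, so they are measurable.

\subsection{The projection in normal coordinates}
Let $\tilde\pi_p\colon V(p)\to N$ be the continuous map with $\tilde\pi_p(p)=e$ and $\pi(q)=\tilde\pi_p(q)\pi(p)$. The maps $g^{-n}$ shrink every path in $V(p)$, so $\rho(-na)\tilde\pi_p(q)\to e$. Thus $\tilde\pi_p$ takes values in $N_a^+$. The same argument with $a'$ and $-a'$ gives
\begin{equation}\label{e:images}
\tilde\pi_p(V_{I_1\cup I_2}(p))\subset N^\chi,\qquad \tilde\pi_p(V_{I_3}(p))\subset N_b^+ .
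\end{equation}

Let $\psi_p$ be the composition of $\tilde\pi_p$ with the homomorphism $N_a^+\to N^\chi$. For typical $q\in V(p)$ we have $\tilde\pi_p=\tilde\pi_q\cdot\tilde\pi_p(q)$. By \eqref{e:fast} and \eqref{e:images}, $\psi_p$ is constant on the $w$-slice through $q$. Typical points are dense in $V(p)$, so $\psi_p=\psi_p(z,y)$ does not depend on $w$.

There are two kinds of changes of base point:
\begin{itemize}
\item $p'=gp$, with $Q=H_{p'}\circ g\circ H_p^{-1}$ and $\phi=\rho(a)$;
\item $p'\in V(p)$ typical, with $Q=H_{p'}\circ H_p^{-1}$ and $\phi(s)=s\,\psi_p(p')^{-1}$.
\end{itemize}
In both cases
\begin{equation}\label{e:psi}
\psi_{p'}\big(Q_1(z),Q_2(z,y)\big)=\phi\big(\psi_p(z,y)\big).
\end{equation}

\begin{prop}\label{p:Y}
We have $n_2=\dim N^\chi$, and each exponent of $\rho$ on $\fn^u$ is a positive multiple of an element of $I^u$. For almost every $p$ the following hold.
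\begin{enumerate}
\item The map $(z,y)\mapsto(z,\psi_p(z,y))$ is a homeomorphism of $\RR^{n_1}\times\RR^{n_2}$ onto $\RR^{n_1}\times N^\chi$. Write its inverse as $(z,s)\mapsto(z,Y_p(z,s))$.
\item The derivative $\partial_zY_p$ exists and is continuous in $(z,s)$.
\item Put $\Psi_p=Y_p(0,\cdot)$. For $s\in N^\chi$ near $e$, the point $\tau_sp$ is a $C^\infty$ function of $\Psi_p(s)$.
\end{enumerate}
\end{prop}

\begin{proof}
Near $p$, the functions $(z,y)$ are coordinates on $V_{I_1\cup I_2}(p)$. Let $\iota(z,y)\in M$ be the corresponding parametrization. Its derivative at $0$ maps $\RR^{n_1}$ into $E^c$ and $\RR^{n_2}$ into $E^u$. By \eqref{e:images}, $\pi(\iota(z,y))=\psi_p(z,y)\pi(p)$. So (Ch) shows that, near the origin,
\begin{equation}\label{e:cone}
\psi_p(z,y)=\psi_p(z',y')\quad\Longrightarrow\quad|y-y'|\le|z-z'| .
\end{equation}
In particular $\psi_p(0,\cdot)$ is injective near $0$, so $n_2\le\dim N^\chi$. Add these inequalities over the classes of positively proportional elements of $I^u$. Since $\dim E^u=\dim N^u$, they are all equalities, and the corresponding $\fn^\chi$ span $\fn^u$.

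By invariance of domain, the map in (1) is a homeomorphism near the origin. By \eqref{e:cone}, its inverse is Lipschitz in $z$. For fixed $s$, the map $z\mapsto\iota(z,Y_p(z,s))$ takes values in one center leaf. Let $\Pi$ be the projection to $E^s\oplus E^u$ along $E^c$. Wherever $\partial_zY_p$ exists,
\[
\Pi\, D_z\iota+(\Pi\, D_y\iota)\,\partial_zY_p=0 .
\]
Near the origin $\Pi D_y\iota$ is injective, so this expresses $\partial_zY_p$ as a continuous function of $(z,s)$. A Lipschitz function whose derivative agrees almost everywhere with a continuous function is $C^1$. Thus (1) and (2) hold on neighborhoods of $(0,0)$ and $(0,e)$ whose size depends on $p$.

The backward iterates of $g$, read in the charts, and those of $\rho(a)$ send any compact set into arbitrarily small neighborhoods of these points. By Poincar\'e recurrence and \eqref{e:psi}, statements (1) and (2) hold globally.

Finally, $V_{I_2}(p)$ has dimension $n_2$ and lies in $V_{I_1\cup I_2}(p)\cap\{z=0\}$. So near $p$ it is parametrized by $\iota(0,\cdot)$. It also lies in $W^u(p)$. The point $\iota(0,\Psi_p(s))$ therefore belongs to $W^u(p)$ and projects to $s\pi(p)$, so it equals $\tau_sp$.
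\end{proof}

In terms of $Y$, equation \eqref{e:psi} reads
\begin{equation}\label{e:Y}
Y_{p'}\big(Q_1(z),\phi(s)\big)=Q_2\big(z,Y_p(z,s)\big).
\end{equation}
For typical $q\in V(p)$, write $z_q$ for its $z$-coordinate in the chart $H_p$, and $s_q=\psi_p(q)$. Then \eqref{e:Y} gives
\begin{equation}\label{e:Psi}
\Psi_q(s)=P\big(Y_p(z_q,ss_q)\big)\quad\text{for some $P\in G$ and all $s\in N^\chi$.}
\end{equation}

\section{Proof of Theorem \ref{t:main}: the shape factor}\label{s:shape}

The \emph{shape} at $p$ is the orbit $S(p)=G\circ\Psi_p$ of the homeomorphism $\Psi_p\colon N^\chi\to\RR^{n_2}$. Equivalently, it is the list of the finite-dimensional spaces of functions $\mathrm{Pol}_\kappa\circ\Psi_p$. Here $\kappa$ runs over the weights of the $y$-coordinates, and $\mathrm{Pol}_\kappa$ is the space of polynomials of weight at most $\kappa$. So $S$ is a measurable map to a standard Borel space.

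Let $\cS$ be the $\sigma$-algebra generated by $S$. By \eqref{e:Y}, $S(gp)=S(p)\circ\rho(a)^{-1}$, so $\cS$ is $g$-invariant.

\begin{lemma}\label{l:indep}
The maps $S$ and $\pi$ are independent with respect to $\mu$.
\end{lemma}

\begin{proof}
For typical $q\in V_{I_3}(p)$ we have $z_q=0$ and $s_q=e$, so $S(q)=S(p)$ by \eqref{e:Psi}. Hence every $A\in\cS$ is saturated by the manifolds $V_{I_3}$, modulo null sets.

Let $\tilde M\to\tilde X$ be the $\RR^k$-suspensions of $(M,\mu)\to(X,m)$. Identify them measurably with $[0,1)^k\times M$ and $[0,1)^k\times X$, and let $T$ be the time-$b$ map. The unstable manifolds of $T$ are the copies of $V_{I_3}$ in $\tilde M$ and of the $N_b^+$-orbits in $\tilde X$. By (V3), $[0,1)^k\times A$ belongs to the Pinsker algebra $\Pi_M$ of $\tilde M$. By (V3) and Lemma \ref{l:erg}, the Pinsker algebra $\Pi_X$ of $\tilde X$ is generated by the first coordinate.

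For a finite partition $\cP$ of $\tilde X$, both $H(\cP\mid\Pi_M)$ and $H(\cP\mid\Pi_X)$ equal $\lim_nh(T^n,\cP)$, by the standard properties of Pinsker algebras. So $\Pi_M$ and $\tilde X$ are conditionally independent over $\Pi_X$. This says that $\mu(A\cap\pi^{-1}A')=\mu(A)m(A')$ for all Borel sets $A'\subset X$.
\end{proof}

The \emph{tangent cone} of a set $\Sigma$ at a point $s_0$ consists, in a chart, of the limits of the directions of $s-s_0$, as $s\to s_0$ in $\Sigma\setminus\{s_0\}$. We say that $\Sigma$ \emph{spans at $s_0$} if this cone spans the tangent space. The points of $\Sigma$ at which it does not span are covered by countably many Lipschitz hypersurfaces \cite[Lemma 15.13]{Ma}.

\begin{prop}\label{p:span}
For almost every $q_0$, every typical $p\in V(q_0)$ and every neighborhood $U$ of $q_0$ in $V(q_0)$, the set
\[
\{s_q:\ q\in U\cap\Omega,\ S(q)=S(q_0)\}\subset N^\chi
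\]
spans at $s_{q_0}$.
\end{prop}

\begin{proof}
Changing $p$ only translates this set. Let $\nu_p$ be the conditional measures of $\mu$ with respect to $\xi\vee\cS$, and put $\bar\nu_p=(\tilde\pi_p)_*\nu_p$. We claim that, for almost every $p$,
\begin{equation}\label{e:null}
\bar\nu_p(\Lambda)=0\quad\text{for every compact Lipschitz hypersurface }\Lambda\subset N_a^+ .
\end{equation}
Given this, $(\psi_p)_*\nu_p$ vanishes on Lipschitz hypersurfaces of $N^\chi$. The proposition then follows by applying the covering statement above to the sets $\psi_p(U\cap\Omega\cap(\xi\vee\cS)(p))$, with $U$ in a countable basis of $V(p)$.

To prove \eqref{e:null}, let $h_X=\log|\det\rho(a)|_{\fn_a^+}|$ be the entropy of $\rho(a)$. Take a finite generating partition $\cP$ for $\rho(a)$ with piecewise smooth boundaries, and pull it back to $M$. Put
\[
i_n(p)=\log\frac{\nu_p(\cP^n(p))}{\mu(\cP^n(p))}.
\]
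By Lemmas \ref{l:indep} and \ref{l:info}, $\int i_n\,d\mu=H(\cP^n)-H(\cP^n\mid\xi\vee\cS)=o(n)$. Also $\mu\{i_n<-t\}\le e^{-t}$ for $t>0$. So $i_n/n\to0$ in $L^1$, and hence almost everywhere along a subsequence. From now on $n$ belongs to this subsequence.

Fix a rational $\eps>0$. By Lemma \ref{l:haar} and the Shannon--McMillan--Breiman theorem, for almost every $p$ and all large $n$,
\[
\nu_p(\cP^n(p))\le e^{-n(h_X-2\eps)} .
\]
Let $D_n(r)$ be the image under $\rho(-na)$ of the ball of radius $r$ about $e$ in $N_a^+$, and put $r_n=e^{-\eps n}$. The $r$-neighborhood of $\partial\cP$ has measure $O(r)$. By the Borel--Cantelli lemma, $D_n(r_n)x\subset\cP^n(x)$ for $m$-almost every $x$ and all large $n$. Therefore, for almost every $p$, for $\bar\nu_p$-almost every $u$ and all large $n$,
\begin{equation}\label{e:mass}
\bar\nu_p\big(D_n(r_n)u\big)\le e^{-n(h_X-2\eps)} .
\end{equation}

Let $\Lambda_0$ be the set of $u\in\Lambda$ for which \eqref{e:mass} holds for all $n\ge n_0$. Choose a maximal family of points $u_i\in\Lambda_0$ such that the sets $D_n(r_n/2)u_i$ are disjoint. Then the sets $D_n(r_n)u_i$ cover $\Lambda_0$. The disjoint sets have volume at least $C^{-1}e^{-nh_X}r_n^d$, where $d=\dim N_a^+$. They lie within distance $Ce^{-\delta n}$ of $\Lambda$, where $\delta>0$ depends only on $\rho(a)$. This neighborhood of $\Lambda$ has volume $O(e^{-\delta n})$, so there are $O(e^{n(h_X-\delta+d\eps)})$ points $u_i$. Hence
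\[
\bar\nu_p(\Lambda_0)=O\big(e^{n(-\delta+(d+2)\eps)}\big).
\]
For small $\eps$ this tends to zero. Since $n_0$ is arbitrary, \eqref{e:null} follows.
\end{proof}

\section{Proof of Theorem \ref{t:main}: smoothness along almost every leaf}\label{s:ae}

\begin{prop}\label{p:ae}
For $\mu$-almost every $p$, the map $N^\chi\to M$, $s\mapsto\tau_sp$, is $C^\infty$.
\end{prop}

In this section the elements $v\in\fn^\chi$ act on functions as left-invariant vector fields.

\begin{proof}
\textbf{Step 1: differentiability.}
Fix a typical $p$, write $Y=Y_p$, and let $B$ be a closed ball about $e$ in $N^\chi$. Consider the map
\[
\Phi\colon\RR^{n_1}\times G\to C^0(B,\RR^{n_2}),\qquad\Phi(z,P)=P\circ Y(z,\cdot)|_B .
\]
It is $C^1$ by Proposition \ref{p:Y}(2). With the left trivialization of $TG$,
\[
D\Phi(z,P)(\zeta,Z)=DP\big(Y(z,\cdot)\big)\big(\partial_zY(z,\cdot)\zeta+Z\circ Y(z,\cdot)\big).
\]
So the rank of $D\Phi(z,P)$ depends only on $z$. Let $O\subset\RR^{n_1}$ be the nonempty open set on which it is maximal.

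Let $q_0\in V(p)$ satisfy Proposition \ref{p:span}, with $z_0=z_{q_0}\in O$. Put $s_0=s_{q_0}$ and $F=Y(z_0,\cdot)$. We claim that $F$ is $C^1$ on the interior of $B$, and that for each $v\in\fn^\chi$ there are $\zeta\in\RR^{n_1}$ and $Z\in\fg$ with
\begin{equation}\label{e:deriv}
vF=\partial_zY(z_0,\cdot)\zeta+Z\circ F\qquad\text{on }\operatorname{int}B .
\end{equation}

The rank theorem gives a neighborhood $\mathcal O$ of $(z_0,\id)$ whose image under $\Phi$ is an embedded finite-dimensional $C^1$ submanifold. (Compose $\Phi$ with a projection onto the image of $D\Phi(z_0,\id)$. The result is a submersion near $(z_0,\id)$, and $\Phi$ is constant on its local fibers.) The tangent space of $\Phi(\mathcal O)$ at $F|_B$ consists of the right-hand sides of \eqref{e:deriv}.

Let $q\in V(p)$ be typical with $S(q)=S(q_0)$, and put $t_q=s_q^{-1}s_0$. By \eqref{e:Psi} there is $P_q\in G$ with
\[
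F(st_q)=P_q\big(Y(z_q,s)\big)\qquad\text{for all }s\in N^\chi .
\]
As $q\to q_0$ in $V(p)$, we have $t_q\to e$ and $z_q\to z_0$. The polynomials in $G$ have bounded degree, so they are determined continuously by interpolation at finitely many points $F(s_i)$. It follows that $P_q\to\id$. Thus there is a neighborhood $U$ of $q_0$ such that $F(\cdot\,t_q)|_B\in\Phi(\mathcal O)$ for all such $q\in U$.

By Proposition \ref{p:span}, the set of these $t_q$ spans at $e$. Let $v$ lie in its tangent cone, and choose elements $t_n=\exp(\eps_nv_n)$ of the set with $\eps_n\downarrow0$ and $v_n\to v$. Put $\Delta_n=(F(\cdot\,t_n)-F)|_B$, which is nonzero because $F$ is injective. The $\Delta_n$ are chords of $\Phi(\mathcal O)$ that tend to zero. So, along a subsequence, $\Delta_n/\|\Delta_n\|$ converges uniformly to a tangent vector $\eta$ of norm one.

On the other hand, $\Delta_n/\eps_n\to vF$ as distributions on $\operatorname{int}B$. Pairing with a test function that does not annihilate $\eta$ shows that $\|\Delta_n\|/\eps_n$ converges. Hence $vF$ is a multiple of $\eta$. This proves \eqref{e:deriv} for a spanning set of vectors $v$, and so for all $v$. In particular all first derivatives of $F$ are continuous, and the claim is proved.

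\medskip
\textbf{Step 2: an invariant formulation.}
Let $\mathcal G_p$ be the space of germs at $e$ of continuous maps $N^\chi\to\RR^{n_2}$, modulo the subspace $\fg\circ\Psi_p$. Define linear maps
\[
A_p\colon\RR^{n_1}\to\mathcal G_p,\quad\zeta\mapsto[\partial_zY_p(0,\cdot)\zeta],\qquad
C_p\colon\fn^\chi\to\mathcal G_p,\quad v\mapsto[v\Psi_p].
\]
The second is defined when $\Psi_p$ is $C^1$ near $e$. Call $p$ \emph{good} if this is so and $\operatorname{Im}C_p\subset\operatorname{Im}A_p$.

Consider a change of base point \eqref{e:Y}, and let $(z_0,s_0)$ be the point that it sends to $(0,e)$. Put $F=Y_p(z_0,\cdot)$ and $P=Q_2(z_0,\cdot)\in G$, so that $\Psi_{p'}\circ\phi=P\circ F$. The map $T\eta=(DP(F)\,\eta)\circ\phi^{-1}$ is an isomorphism from germs at $s_0$ to germs at $e$. Differentiating \eqref{e:Y}, we get
\begin{equation}\label{e:T}
\begin{gathered}
T(\fg\circ F)=\fg\circ\Psi_{p'},\qquad T(vF)=(\phi_*v)\Psi_{p'},\\
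T\big(\partial_zY_p(z_0,\cdot)\zeta\big)\equiv\partial_zY_{p'}(0,\cdot)\,DQ_1(z_0)\zeta\pmod{\fg\circ\Psi_{p'}} .
\end{gathered}
\end{equation}
The last relation uses that $t\mapsto Q_2(z_0+t\zeta,\cdot)$ is a curve in $G$. Note that $\phi_*$ permutes the left-invariant vector fields.

By \eqref{e:deriv} and \eqref{e:T}, almost every point of the nonempty open set
\[
\{q\in V(p):\ z_q\in O,\ s_q\in\operatorname{int}B\}
\]
is good. By \eqref{e:T} the set of good points is $g$-invariant. It therefore lies in the Pinsker algebra and is saturated by unstable manifolds modulo null sets. So almost every point is good.

\medskip
\textbf{Step 3: the exponents.}
By Step 1 and Fubini's theorem, for almost every $z_0\in O$ the homeomorphism $Y_p(z_0,\cdot)$ is $C^1$ on $\operatorname{int}B$. By Sard's theorem, its derivative is invertible at the preimage of almost every $y$ in the open set $Y_p(z_0,\operatorname{int}B)$. By \eqref{e:Psi} and (V2), $D\Psi_q(e)$ is invertible on a set of positive $\mu$-measure.

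By \eqref{e:Y}, this set is $g$-invariant, and on it $D\Psi_q(e)$ is a measurable conjugacy between $\rho(a)|_{\fn^\chi}$ and $Dg|_{E_2}$. Hence the exponents of $\rho(a)$ on $\fn^\chi$ are the numbers $\la(a)$, $\la\in I_2$.

\medskip
\textbf{Step 4: the center term vanishes.}
At a good point, $C_p=A_pL_p$ for a unique linear map
\[
L_p\colon\fn^\chi\to\RR^{n_1}/\ker A_p ,
\]
which depends measurably on $p$. Apply \eqref{e:T} with $p'=gp$, for which $DQ_1(0)$ is the matrix of $Dg|_{E_1}$. It shows that $\ker A_p$ is an invariant subbundle of $E_1$, and that $L_{gp}\circ\rho(a)=Dg\circ L_p$. Therefore
\[
\|L_p\|\le\|Dg^n|_{E_1(g^{-n}p)}\|\;\|L_{g^{-n}p}\|\;\|\rho(-na)|_{\fn^\chi}\| .
\]
By Step 3 and \eqref{e:order}, the product of the first and last factors tends to zero. By recurrence, the middle factor is bounded along a subsequence. So $L_p=0$ almost everywhere.

Thus for each $v$ there is a polynomial vector field $Z_v$ with $v\Psi_p=Z_v\circ\Psi_p$ near $e$. By induction on the order of derivatives, $\Psi_p$ is $C^\infty$ near $e$. By Proposition \ref{p:Y}(3), so is $s\mapsto\tau_sp$. Finally $\tau_sp=f^n(\tau_{\rho(-na_0)s}f^{-n}p)$, so recurrence extends smoothness to all of $N^\chi$.
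\end{proof}

\section{Proof of Theorem \ref{t:main}: uniform regularity}\label{s:unif}

Propositions \ref{p:Y} and \ref{p:ae} hold for almost every ergodic component $\mu$. So for each exponent $\chi$ of $\rho$ on $\fn^u$, the map $N^\chi\ni s\mapsto\tau_sp$ is smooth for volume-almost every $p$. Embed $M$ in a Euclidean space, and extend $f$ to a smooth map with bounded derivatives. Choose a norm on $\fn^u$ with $|\rho(a_0)v|\ge\theta|v|$, where $\theta>1$.

\begin{lemma}\label{l:unif}
For $p\in M$ and unit vectors $v\in\fn^\chi$, the curves $\gamma_{p,v}(t)=\tau_{\exp tv}\,p$ are $C^\infty$, with uniformly bounded derivatives of each order.
\end{lemma}

\begin{proof}
Let $B$ be the exponential of the closed unit ball of $\fn^\chi$, and let $l$ satisfy $\theta^{-l}\|Df\|\le1/4$. Put
\[
K(p)=\sup\{|\gamma_{q,v}^{(l)}(0)|:\ q\in\tau(B)p,\ |v|=1\},
\]
which is finite almost everywhere. Take $r>0$ so small that $\exp(tv)\,\rho(-a_0)B\subset B$ for $|t|\le r$ and $|v|=1$. Let $\omega$ bound the diameters of all the arcs $\gamma_{q,v}([-r,r])$. We have $\omega\to0$ as $r\to0$, and we may assume $\omega\le1$.

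Let $q\in\tau(\rho(-a_0)B)p$ and $\gamma=\gamma_{q,v}$. The Landau--Kolmogorov inequality gives
\[
|\gamma^{(j)}(0)|\le C_l\,\omega^{1-j/l}\big(K(p)+\omega r^{-l}\big)^{j/l},\qquad 1\le j\le l .
\]
In Fa\`a di Bruno's formula for $(f\circ\gamma)^{(l)}$, each term other than $Df\cdot\gamma^{(l)}$ contains at least two derivatives of $\gamma$, of total order $l$. Hence
\[
|(f\circ\gamma)^{(l)}(0)|\le\|Df\|K(p)+C_l'\,\omega\big(K(p)+\omega r^{-l}\big).
\]
Each curve in the definition of $K(fp)$ has the form $t\mapsto f(\gamma(t/\theta'))$, with $\theta'\ge\theta$ and $\gamma$ as above. For small $r$ we obtain
\[
K(fp)\le\tfrac12K(p)+C_l''.
\]
By recurrence, $K\le2C_l''$ almost everywhere, and so on a dense set. This holds for all large $l$. Since $\gamma_{p,v}$ depends continuously on $p$ in the $C^0$ topology, the bounds extend to every $p$.
\end{proof}

\subsection{Proof of (1)}
Let $\Theta_p\colon N^u\to W^u(p)$ be the homeomorphism $u\mapsto\tau_up$. Choose a basis $v_i$ of $\fn^u$ adapted to the subalgebras $\fn^\chi$, and view the $v_i$ as right-invariant vector fields. By Lemma \ref{l:unif}, $\sum_iv_i^{2l}\Theta_p$ is bounded, uniformly in $p$, for each $l$. The operator $\sum_iv_i^{2l}$ is elliptic. So $\Theta_p$ is $C^\infty$, with uniform bounds, and it depends continuously on $p$ in the $C^\infty$ topology.

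It remains to bound from below the Jacobian $J(p)$ of $\Theta_p$ at $e$. The function $J$ is continuous, and the Jacobian of $\Theta_p$ at $u$ is $J(\tau_up)$. Since $\Theta_p$ is an open map, the open set $\{J>0\}$ is dense. With $J^u=|\det Df|_{E^u}|$, we have
\[
J(fp)\,|\det\rho(a_0)|_{\fn^u}|=J^u(p)\,J(p).
\]
Let $B^u$ be the unit ball of $N^u$. If $J(p)>0$ and $q\in\tau(B^u)p$, then
\[
\frac{J(q)}{J(p)}=\frac{J(f^{-n}q)}{J(f^{-n}p)}\prod_{j=1}^n\frac{J^u(f^{-j}q)}{J^u(f^{-j}p)} .
\]
The product is uniformly bounded, by the usual distortion estimate. If $p$ is backward recurrent, the first factor tends to $1$ along a subsequence, so $J(q)\le CJ(p)$.

Now $\int_{B^u}J(\tau_up)\,du$ is the leaf volume of $\tau(B^u)p$, which is uniformly bounded below. Hence $J\ge c>0$ at all backward recurrent points of $\{J>0\}$. These points are dense, so $J\ge c$ everywhere. This proves (1) for $W^u$. For $W^s$, replace $a_0$ by $-a_0$.

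\subsection{Proof of (2)}
By \cite{BB}, the bundles $E^c\oplus E^s$ and $E^c\oplus E^u$ are tangent to invariant foliations $W^{cs}$ and $W^{cu}$, subfoliated by $W^c$ and the strong foliations. If $f$ is $r$-normally hyperbolic, their leaves are uniformly $C^{r+}$ \cite{HPS,PSW}. This always applies with $r=1$.

Near $x_0\in X$, write $x=u_1u_2x_0=u_3u_4x_0$, with small $u_1,u_4\in N^s$ and $u_2,u_3\in N^u$. Then $(u_2,u_4)$ are smooth coordinates. The function $u_2\circ\pi$ is constant on local leaves of $W^{cs}$, and by (1) it is uniformly smooth along $W^u$. By Journ\'e's lemma \cite{Jo} it is $C^{r+}$. The same holds for $u_4\circ\pi$. So $\pi$ is $C^{r+}$, and it is a submersion by (1). \qed

\section{Proof of Theorem \ref{t:circle} and Corollary \ref{c:DX}}

\subsection{Proof of Theorem \ref{t:circle}}
Since $\pi$ is a $C^1$ submersion, the quotient of the invariant volume by the pull-back of Haar volume is a continuous $\al$-invariant norm on $E^c$. So $f$ is $r$-normally hyperbolic for all $r$. Hence $\pi$ and this norm are $C^\infty$. The length of a fiber is a continuous $\rho$-invariant function, so it is constant.

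Pass to a cover on which $E^c$ is oriented and to a finite index subgroup. As in \cite{DX}, $M$ is now a smooth principal circle bundle over $X$, and $\al$ acts by bundle automorphisms. The rest is an application of cocycle rigidity.

The real Euler class is $\rho$-invariant. By Nomizu's theorem, it is represented by right-invariant $2$-forms, which form an affine space over $d\fn^*$. The map $\rho(a_0)^*-1$ is invertible on $d\fn^*$. So exactly one representative $\omega$ is $\rho(a_0)$-invariant, and by commutativity $\omega$ is $\rho$-invariant.

Choose a connection form $\vartheta$ with curvature $\omega$. Then $\al(c)^*\vartheta-\vartheta=\pi^*\eta_c$, where the $\eta_c$ are closed $1$-forms. Their classes form a cocycle with values in $H^1(X;\RR)$. This cocycle is a coboundary, since $\rho(a_0)^*-1$ is invertible there. After adding a closed form to $\vartheta$, we have $\eta_c=d\beta_c$ with $\int\beta_c\,dm=0$, and $\beta$ is a smooth real cocycle over $\rho$.

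As $\rho$ has no rank-one factor, $\ZZ^k$ contains a copy of $\ZZ^2$ whose nonzero elements act ergodically \cite[\S2]{RW}. For such actions every smooth real cocycle is smoothly cohomologous to a constant \cite{GS}. So $\beta_c=\varphi\circ\rho(c)-\varphi$ with $\varphi$ smooth, and $\vartheta-\pi^*d\varphi$ is an $\al$-invariant connection with curvature $\omega$.

The horizontal lifts of the right-invariant vector fields and the vertical generator span a central extension of $\fn$. This nilpotent Lie algebra frames $M$ and is normalized by $\al$. Hence $M$ is a nilmanifold and $\al$ is affine.

If no two exponents add up to zero, invariance forces $\omega=0$. The holonomy $\Gamma\to\RR/\ZZ$ of the flat connection is $\rho$-invariant. So it factors through the cokernel of $\rho(a_0)-1$ on $\Gamma/[\Gamma,\Gamma]$, which is finite. On the corresponding finite cover the action is a product. \qed

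\subsection{Proof of Corollary \ref{c:DX}}
Pass to a cover of degree at most two on which $E^u$ is oriented, and to a finite index subgroup. By Bohnet's theorem \cite{Bo}, $W^c$ then has trivial holonomy, its leaf space is a torus, and the partially hyperbolic element induces a hyperbolic automorphism on it. Homeomorphisms commuting with this automorphism are affine \cite{Wal}. So $\al$ is fibered over an affine action $\rho$.

A hyperbolic toral automorphism with one-dimensional unstable bundle is irreducible. Thus, if $\rho$ had a rank-one factor, its kernel would have rank $k-1$. Let $c\in\ker\rho$, and suppose that $\la(c)>0$ for some $\la\in I^u$. By (V1), $W^u(p)$ then contains a nontrivial unstable manifold of $\al(c)$. This manifold lies in a fiber of $\pi$, contrary to Lemma \ref{l:tau}. The same applies to $-c$ and to $E^s$. So all exponents on $E^s\oplus E^u$ vanish on $\ker\rho$ and are proportional, contrary to the hypothesis. Hence Theorem \ref{t:main} applies.

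The pathological case of \cite[Theorem 2]{DX} requires a one-dimensional coarse Lyapunov bundle. Condition (A) of that paper makes this bundle the unstable bundle of a partially hyperbolic element. This gives (a).

A maximal Cartan action also has such an element, because it is full \cite{DX}. Its transverse exponents are pairwise non-proportional, and by Theorem \ref{t:main}(1) they are the exponents of $\rho$. So (b) follows from Theorem \ref{t:circle}. \qed

\section{Proof of Theorem \ref{t:sharp}}

The construction uses a twisted cohomological equation, as in the examples of de la Llave \cite{Ll}. Let $\rho$ be the $\ZZ^2$-action on $\TT^3$ given by the squares of two independent units of a totally real cubic field. It has no rank-one factor. Choose $a_0\ne0$ and an exponent $\chi$ of $\rho$ such that $\chi(a_0)$ is positive and has the least absolute value among the exponents at $a_0$. Let $v\neq 0$ satisfy $\rho(c)v=e^{\chi(c)}v$ for all $c$.

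Let $\phi_t$ be the geodesic flow on the unit tangent bundle $F$ of a closed hyperbolic surface. Let $U$ be the unstable horocycle field, so that $D\phi_tU=e^tU$. For $\varphi\in C^\infty(F)$ put
\[
h=\int_0^\infty e^{-rt}\,\varphi\circ\phi_t\,dt .
\]
This function is $C^1$, because $\|D\phi_t\|\le Ce^{|t|}$ and $r\ge2$. For every $T\in\RR$,
\begin{equation}\label{e:h}
e^{rT}h-h\circ\phi_T=e^{rT}\int_0^Te^{-rt}\,\varphi\circ\phi_t\,dt .
\end{equation}
Let $\beta_c$ be this smooth function for $T=\chi(c)/r$. On $\TT^3\times F$ define
\[
\al(c)(x,y)=\big(\rho(c)x+\beta_c(y)v,\ \phi_{\chi(c)/r}\,y\big),\qquad\pi(x,y)=x+h(y)v .
\]

The maps $\al(c)$ are smooth and preserve volume. The volume preserving $C^1$ diffeomorphism $(x,y)\mapsto(\pi(x,y),y)$ conjugates $\al(c)$ to $\rho(c)\times\phi_{\chi(c)/r}$. So $\al$ is an ergodic action fibered over $\rho$. The center rates of $\al(a_0)$ lie between $e^{-\chi(a_0)/r}$ and $e^{\chi(a_0)/r}$. Hence $\al(a_0)$ is $r'$-normally hyperbolic for all $r'<r$.

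The center leaves are translates of the graph of $-hv$. Suppose that $h$ is $C^r$. Apply $U^r$ to \eqref{e:h} at a periodic point $y_0$ of period $T$. The left side vanishes, so
\[
\int_0^T(U^r\varphi)(\phi_ty_0)\,dt=0 .
\]
Since $U$ is transverse to the periodic orbit, we can choose $\varphi$ for which this integral is nonzero. Then no center leaf is $C^r$.

For the second example, take $F=\RR P^1$, $\phi_t(y)=e^ty$, $U=\partial_y$ and $y_0=0$, with $\varphi^{(r)}(0)\neq0$. The same argument applies. \qed

\end{document}
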